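\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bigO}{\mathcal{O}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Smallest gaps and bulk universality of the\\ two-dimensional Coulomb gas for all $\beta\leq 4$}
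\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional Coulomb gas with a general potential at any inverse temperature $0<\beta\leq 4$. We prove that its microscopic statistics in the bulk converge to a mixing point process which depends only on $\beta$. We deduce that the smallest gaps, multiplied by $n^{\frac12+\frac1{\beta+2}}$, converge jointly with their locations to a Poisson point process. The $k$-th smallest rescaled gap has a limiting density proportional to $x^{(\beta+2)k-1}e^{-\cJ x^{\beta+2}/(\beta+2)}$, where $\cJ=\pi\kappa_\beta\int\rho^{2+\beta/2}$, $\rho$ is the equilibrium density and $\kappa_\beta$ is universal. This extends results of Shi and Jiang and of Charlier for $\beta=2$, and carries the existence of the microscopic limit beyond the range $\beta\leq2$ of Boursier and Lebl\'e. The main tool is a new inequality of Lee--Yang type, which bounds the influence of a boundary condition by the amplitude for inserting half a particle.
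\end{abstract}

\section{Introduction}

The object of this paper is the probability measure
\begin{align}\label{gas}
\frac{1}{Z_{n}}\prod_{1\leq j<k\leq n}|z_j-z_k|^{\beta}\prod_{j=1}^n e^{-\frac{\beta}{2}nQ(z_j)}d^2z_j,\qquad z_1,\ldots,z_n\in\C,
\end{align}
which describes $n$ equal charges in the potential $Q$ at inverse temperature $\beta>0$. For $\beta=2$ it is the eigenvalue law of a random normal matrix, and it is determinantal. For $\beta=2m$ and $Q(z)=|z|^2$ it is the squared modulus of Laughlin's wave function at filling $1/m$. For other values of $\beta$ no such algebraic structure is available.

\medskip On the macroscopic scale the particles follow an equilibrium measure that does not depend on $\beta$. The temperature becomes visible at the scale $n^{-1/2}$ of the typical spacing. Simulations indicate that at this scale the gas is a homogeneous fluid up to $\beta\approx140$ \cite{CLWH}. In a fluid the local statistics should have a unique limit, independent of $Q$, and exceptionally close pairs should occur independently of each other. We prove both statements for every $\beta\leq4$.

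\medskip Poisson limits for smallest gaps are known for many one-dimensional models, see e.g.\ \cite{So,BAB,FW}. In the plane, Shi and Jiang \cite{SJ} treated the Ginibre ensemble. Charlier \cite{Ch} extended their theorem, still at $\beta=2$, to regular potentials that are real analytic near a droplet bounded by a smooth Jordan curve; that work is the starting point of ours. For general $\beta$, separation estimates were obtained in \cite{Am,AR}, and Thoma \cite{Th} found the exact order of the smallest gaps by proving tightness. To get a limit law one needs to know the microscopic limit of the gas. The large deviation principle and the local laws of \cite{LS,AS} hold for all $\beta$, but yield only subsequential limits. Very recently, Boursier and Lebl\'e \cite{BL} proved existence and uniqueness of the infinite-volume limit, with exponential decay of correlations, for $\beta\leq2$. For Laughlin's functions, the thermodynamic limit and clustering were established on thin cylinders in \cite{JLS,SW}, and the preprint \cite{OAI} proves a spectral gap for the parent Hamiltonian at filling $1/3$. These last results use that the wave function is a polynomial, and say nothing about $2<\beta<4$.

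\medskip We assume that $Q\in C^2(\C)$ and that $Q(z)\geq(2+\epsilon)\log|z|$ for some $\epsilon>0$ and all large $|z|$. Write $U^\sigma(z)=\int\log|z-w|d\sigma(w)$. By \cite{ST,HM}, the mean empirical measure of \eqref{gas} converges to a probability measure $\mu$ with compact support $\cS$, characterized by the existence of a constant $F_Q$ such that
\begin{align}\label{zeta}
\zeta:=\tfrac12Q-U^\mu-F_Q\geq0\ \text{ on }\C,\qquad \zeta=0\ \text{ on }\cS.
\end{align}
Its density is $\rho=\frac{\Delta Q}{4\pi}\mathbf 1_{\cS}$. We call $Q$ \emph{admissible} if, in addition, $\Delta Q$ is locally H\"older continuous and $\partial\cS$ has zero area. The \emph{bulk} $\cB=\{z\in\cS^\circ:\Delta Q(z)>0\}$ then satisfies $\mu(\cB)=1$.

\medskip Label the particles by increasing imaginary part, and let $\HH_+=\{u:\im u\geq0\}$. The gaps and their locations form the following point process on $\HH_+\times\C$:
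\begin{align*}
\chi^{(n)}=\sum_{1\leq i<j\leq n}\delta_{(a_n(z_j-z_i),\,z_i)},\qquad a_n=n^{\frac12+\frac1{\beta+2}}.
\end{align*}

\begin{theorem}\label{thm:gaps}
For each $\beta\in(0,4]$ there is a constant $\kappa_\beta\in(0,\infty)$ such that, for every admissible $Q$, the process $\chi^{(n)}$ converges weakly as $n\to\infty$ to the Poisson point process on $\HH_+\times\C$ with intensity
\begin{align}\label{intensity}
\kappa_\beta\,|u|^\beta\rho(v)^{2+\frac\beta2}\,d^2u\,d^2v.
\end{align}
\end{theorem}

\begin{remark}
The whole gas is covered, including the edge. The droplet may have several components, holes and singular boundary points, and $\zeta$ may vanish outside $\cS$. Thus, already for $\beta=2$, where $\kappa_2=\pi$, this removes two of the assumptions discussed in \cite[Remark 1.2]{Ch}.
\end{remark}

Let $(t_k^{(n)}e^{i\theta_k^{(n)}},v_k^{(n)})$, $k\geq1$, be the points of $\chi^{(n)}$, ordered so that $0<t_1^{(n)}\leq t_2^{(n)}\leq\cdots$.

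\begin{corollary}\label{cor}
Let $\beta\in(0,4]$, let $Q$ be admissible, and set $\cJ=\pi\kappa_\beta\int\rho^{2+\beta/2}d^2z$. For fixed $k$, the triple $(t_k^{(n)},\theta_k^{(n)},v_k^{(n)})$ converges in law to a triple of independent variables. The first has density
\begin{align}\label{density}
\frac{\cJ^k}{(k-1)!\,(\beta+2)^{k-1}}\,x^{(\beta+2)k-1}e^{-\frac{\cJ}{\beta+2}x^{\beta+2}},\qquad x>0,
\end{align}
the second is uniform on $[0,\pi)$, and the third has density proportional to $\rho^{2+\beta/2}$.
\end{corollary}

These statements rest on our second main result, which also identifies $\kappa_\beta$. We identify a configuration $X$ with its counting measure and write $f(X)=\sum_{x\in X}f(x)$.

\begin{theorem}\label{thm:bulk}
For each $\beta\in(0,4]$ there is a point process $\cX_\beta$ on $\C$ of intensity one, invariant under translations and rotations, with the following properties.
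\begin{enumerate}
\item[(i)] If $Q$ is admissible and $p_1,\ldots,p_k\in\cB$ are distinct, the configurations
\[
\big\{\sqrt{n\rho(p_i)}\,(z_j-p_i):1\leq j\leq n\big\},\qquad i=1,\ldots,k,
\]
converge jointly in law to $k$ independent copies of $\cX_\beta$.
\item[(ii)] There is $c>0$ such that, for all continuous compactly supported $f,g\geq0$,
\[
\mathrm{Cov}\big(e^{-f(\cX_\beta)},e^{-g(\cX_\beta-a)}\big)=\bigO(|a|^{-c}),\qquad\text{as }|a|\to\infty.
\]
\item[(iii)] The two-point function of $\cX_\beta$ is continuous and equals $(\kappa_\beta+o(1))|x-y|^\beta$ as $x-y\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
No subsequence and no averaging over $p_i$ is needed in (i). For $\beta\leq2$ the rate in (ii) is weaker than the exponential decay of \cite{BL}; the point of Theorem \ref{thm:bulk} is that it covers the whole interval between $2$ and $4$. We have no formula for $\kappa_\beta$ when $\beta\neq2$, and we do not treat $\beta>4$. The restriction $\beta\leq4$ enters only through Lemma \ref{lem:stable}, which is false for larger $\beta$.
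\end{remark}

\subsubsection*{Two examples.}
For $Q(z)=(|z|^2-\tau\re z^2)/(1-\tau^2)$ with $0\leq\tau<1$, and for $Q(z)=a\log(1+|z|^2)$ with $a>1$, one finds respectively
\[
\cJ=\frac{\kappa_\beta}{\pi^{\beta/2}}(1-\tau^2)^{-1-\frac\beta2},\qquad
\cJ=\frac{\kappa_\beta}{\pi^{\beta/2}}\,a^{2+\frac\beta2}\,\frac{1-(1-1/a)^{\beta+3}}{\beta+3}.
\]
At $\beta=2$ these agree with the values in \cite{Ch} for the elliptic Ginibre and induced spherical ensembles.

\paragraph{Outline.} We view the gas as two superposed gases at inverse temperature $\beta/2\leq2$. To compare two boundary conditions outside a large disk, we let the exterior charges of the two layers switch separately from one boundary condition to the other, with a fugacity $t$. The resulting partition functions have no zeros for $\re t>0$. The Schwarz lemma then bounds the $t$-derivative of the density at a point by the amplitude for inserting there a particle in one layer only. This amplitude is the order parameter of a continuous symmetry, and a Mermin--Wagner argument shows that it is small.

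Section \ref{sec:estimates} states these two inequalities and the comparison theorem that they imply. The main results are deduced in Section \ref{sec:proofs}. The comparison theorem is proved in Appendix \ref{app:comparison}, the two inequalities in Appendix \ref{app:ineq}, and an auxiliary lemma on a single layer in Appendix \ref{app:stable}.

\section{Estimates on the local statistics}\label{sec:estimates}

We write $D(x,r)$ for the open disk, $D_r=D(0,r)$, and $\Pi(S)=\prod_{\{x,y\}\subset S}|x-y|$. The positive constants $c,C$ may change from line to line. Let $\rho_k$ be the $k$-point correlation function of \eqref{gas}, with $\rho_0=1$.

\begin{theorem}[Density bound]\label{thm:Thoma}\cite[Theorems 2 and 3]{Th}
Let $\beta>0$ and suppose that $\Delta Q$ is bounded above. Then $\rho_1\leq Cn$ on $\C$, where $C$ depends only on $\beta$ and $\sup\Delta Q$. If the positions of some particles are fixed, the same bound holds for the one-point function of the others.
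\end{theorem}

Under the same assumption, it follows that
\begin{align}\label{chain}
\rho_k(w_1,\ldots,w_k)\leq Cn\,\rho_{k-1}(w_1,\ldots,w_{k-1})\prod_{i<k}\big(1\wedge\sqrt n|w_i-w_k|\big)^\beta.
\end{align}
Indeed, let $I=\{i<k:|w_i-w_k|\leq n^{-1/2}\}$. The function
\[
w\mapsto\rho_k(w_1,\ldots,w_{k-1},w)\,e^{Cn|w-w_k|^2}\prod_{i\in I}(\sqrt n|w-w_i|)^{-\beta}
\]
is an integral of exponentials of subharmonic functions, hence subharmonic. By Theorem \ref{thm:Thoma} it is at most $Cn\rho_{k-1}$ on the circle $|w-w_k|=2n^{-1/2}$, and therefore also at $w_k$.

\medskip Next, let $q_j$ be the conditional density of $z_j$ given the other particles, and set
\begin{align}\label{defu}
u(z)=\sum_{k=1}^n\log|z-z_k|-nU^\mu(z),\qquad u_j(z)=u(z)-\log|z-z_j|,\qquad m_j=\sup_\C u_j.
\end{align}
Then $q_j$ is proportional to $e^{\beta(u_j-n\zeta)}$. The function $u_j$ is subharmonic off $\cS$ and tends to $-\infty$ at infinity, so it attains its maximum at some $z_*\in\cS$. Since $u_j-n\zeta+Cn|z-z_*|^2$ is subharmonic on $D(z_*,n^{-1/2})$, the integral of $e^{\beta(u_j-n\zeta)}$ over this disk is at least $cn^{-1}e^{\beta m_j}$. Hence
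\begin{align}\label{qj}
q_j(z)\leq Cn\,e^{\beta(u_j(z)-m_j)}e^{-\beta n\zeta(z)}\leq Cn\,e^{-\beta n\zeta(z)}.
\end{align}
This is the method of Lagrange polynomials of \cite{Am,AR}. By \eqref{qj} and the growth of $Q$, if $\cK$ is a sufficiently large closed disk, all particles lie in $\cK$ with probability $1-\bigO(e^{-cn})$. The bound \eqref{qj} remains true if we condition on this event.

\medskip For $p\in\cB$ and $\vartheta\in\R$, consider the random configuration
\[
X=\big\{e^{-i\vartheta}\sqrt{n\rho(p)}\,(z_j-p):1\leq j\leq n\big\}.
\]
We call $X$ an \emph{$(L,K)$-window} if $n\leq L^K$, $\rho(p)\geq1/K$, the closed disk of center $p$ and radius $4L/\sqrt{n\rho(p)}$ lies in $\cB$, and $|\rho/\rho(p)-1|\leq L^{-10}$ on this disk. The following theorem is the heart of the paper.

\begin{theorem}[Bulk comparison]\label{thm:comparison}
Let $\beta\in(0,4]$, $K\geq1$, and let $Q_1,Q_2$ be admissible. There are $c,C>0$ with the following property. Let $L\geq2$, and let $X_1,X_2$ be $(L,K)$-windows for $Q_1,Q_2$, with possibly different $n$, $p$ and $\vartheta$. Then
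\begin{align*}
\E\Big|\E\big[e^{-f(X_1)}\,\big|\,X_1\setminus D_{L^{3/4}}\big]-\E\big[e^{-f(X_2)}\big]\Big|\leq CL^{-c}
\end{align*}
for every Borel function $f:\C\to[0,\log L]$ that vanishes outside $D_{\sqrt L}$.
\end{theorem}

Its proof uses two inequalities, which hold in the following setting. Let $\beta\in(0,4]$ and $\gamma=\beta/2$. Fix $R>0$, an integer $d\geq1$, a finite set $Y\subset\C\setminus \overline{D_R}$ and a subset $\eta\subset Y$. Let $W:\overline{D_R}\cup Y\to\R$ be $C^2$ on $\overline{D_R}$. For finite sets $S\subset D_R\cup Y$ and $A\subset D_R$, put
\begin{align}\label{Phi}
\Psi(S)=\mathbf 1_{\{|S|=d\}}\,\Pi(S)^\gamma e^{-\gamma W(S)},\qquad
\Phi_t(A)=\sum_{\xi\subset Y}t^{|\xi\triangle\eta|}\,\Psi(A\cup\xi).
\end{align}
Let $dA=\sum_{k\geq0}\frac1{k!}d^2a_1\cdots d^2a_k$ be the natural measure on finite subsets of $D_R$. For a bounded Borel function $f$ and $x\in D_R$, define the polynomials in $t$
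\begin{gather*}
Z=\int\Phi_t(A)^2e^{-f(A)}dA,\qquad
N=\int\Phi_t(A\cup\{x\})^2e^{-f(A)}dA,\\
M=\int\Phi_t(A)\Phi_t(A\cup\{x\})e^{-f(A)}dA.
\end{gather*}
For $t>0$, the point process $P_{t,f}=Z^{-1}\Phi_t(A)^2e^{-f(A)}dA$ has intensity $e^{-f(x)}N/Z$ at $x$. As $t$ goes from $0$ to $\infty$, it interpolates between the Coulomb gases in $D_R$ with exterior charges $\eta$ and $Y\setminus\eta$, provided both sets have at most $d$ points.

\begin{proposition}[Lee--Yang inequality]\label{prop:LY}
The polynomial $Z$ has no zeros with $\re t>0$, and
\begin{align}\label{LY}
\Big|t\frac{\partial}{\partial t}\log\frac NZ\Big|\leq\frac{2M}{\sqrt{ZN}},\qquad t>0.
\end{align}
\end{proposition}

\begin{proposition}[Mermin--Wagner inequality]\label{prop:MW}
There are $c,r_0>0$, depending only on $\beta$, such that the following holds. Suppose that $\Delta W\leq7$ on $D_R$, $|x|\leq R/4$, $r_0\leq r\leq R/16$, and $f=0$ outside $D(x,r)$. Then, for all $t,b>0$,
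\begin{align*}
\frac{M}{\sqrt{ZN}}\leq e^{-cb}+P_{t,f}(\Sigma<b)^{1/2},\qquad\text{where}\quad
\Sigma(A)=\sum_{\substack{a\in A\\ 2r\leq|a-x|\leq R/8}}\frac1{|a-x|^2}.
\end{align*}
\end{proposition}

\begin{remark}
It is essential that the number of exterior sites does not appear in \eqref{LY}. By the heuristics of Girvin and MacDonald \cite{GM}, $M/\sqrt{ZN}$ should decay only like $R^{-\beta/8}$, which is too slow to change a boundary condition one particle at a time.
\end{remark}

\section{Proofs of main results}\label{sec:proofs}

We may change $Q$ outside a large disk so that $\Delta Q$ becomes bounded while \eqref{zeta} still holds with the same $\mu$. By the remark after \eqref{qj}, this changes \eqref{gas} by $\bigO(e^{-cn})$ in total variation. We can therefore use \eqref{chain} throughout this section.

\begin{proof}[Construction of $\cX_\beta$ and proof of Theorem \ref{thm:bulk} (i), (ii)]
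Let $X^{(n)}$ be the configuration obtained for $Q(z)=|z|^2$, $p=0$ and $\vartheta=0$. For large $n$ and $n\leq n'\leq n^2$, both $X^{(n)}$ and $X^{(n')}$ are $(n^{1/4},10)$-windows. Apply Theorem \ref{thm:comparison} along the sequence $n,n^2,n^4,\ldots$ and sum the errors. This gives
\begin{align}\label{cauchy}
\big|\E e^{-f(X^{(n)})}-\E e^{-f(X^{(n')})}\big|\leq Cn^{-c}\qquad\text{for all }n'\geq n,
\end{align}
whenever $0\leq f\leq\frac14\log n$ and $f$ vanishes outside $D_{n^{1/8}}$. The sequence $X^{(n)}$ is tight by Theorem \ref{thm:Thoma}, so it converges in law. We call the limit $\cX_\beta$. Any fixed translate or rotation of $X^{(n)}$ is also an $(n^{1/4},10)$-window for large $n$, and so has the same limit. This proves the invariance.

Let $Q$ be admissible, and let $\alpha\in(0,1]$ be a H\"older exponent of $\Delta Q$ near $p_1,\ldots,p_k$. Put $L=n^{\alpha/25}$. Then $(L/\sqrt n)^\alpha=o(L^{-10})$, so the $k$ configurations in (i), and also $X^{(n)}$, are $(L,K)$-windows for some fixed $K$. The $k$ disks that correspond to $D_{L^{3/4}}$ are disjoint for large $n$. Conditioning on the exterior of each of them in turn, Theorem \ref{thm:comparison} shows that the joint Laplace functional converges to a product of Laplace functionals of $\cX_\beta$. This is (i).

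For (ii), take $n=\lceil|a|^9\rceil$. By \eqref{cauchy}, replacing $\cX_\beta$ with $X^{(n)}$ changes the covariance by $\bigO(n^{-c})$. For large $|a|$, the configuration $X^{(n)}$ is an $(|a|,10)$-window and $g(\cdot-a)$ vanishes on $D_{|a|^{3/4}}$. Theorem \ref{thm:comparison}, applied with $X_1$ and $X_2$ both distributed as $X^{(n)}$, gives the claim.
\end{proof}

To reach the scale of the smallest gaps we need pointwise convergence of correlation functions.

\begin{lemma}\label{lem:corr}
The $m$-point function of $\cX_\beta$ has the form $\Pi(\mathbf x)^\beta h_m(\mathbf x)$, with $h_m$ continuous on $\C^m$. Let $p_1,\ldots,p_k\in\cB$ be distinct. For $\mathbf x_i=(x_{i,1},\ldots,x_{i,m})$, set $w_{i,j}=p_i+x_{i,j}/\sqrt{n\rho(p_i)}$. Then, locally uniformly on $\C^{mk}$,
\begin{align}\label{corr}
\frac{\rho_{mk}(w_{1,1},\ldots,w_{k,m})}{\prod_{i=1}^k(n\rho(p_i))^m\,\Pi(\mathbf x_i)^\beta}\longrightarrow\prod_{i=1}^kh_m(\mathbf x_i).
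\end{align}
\end{lemma}

\begin{proof}
The left-hand side is bounded by \eqref{chain}. By Taylor's formula, $\frac n2Q(p_i+x/\sqrt{n\rho(p_i)})$ is the real part of a holomorphic polynomial plus $\frac\pi2|x|^2+o(1)$, locally uniformly in $x$. So the left-hand side of \eqref{corr} equals
\begin{align}\label{Gomega}
e^{-\frac{\pi\beta}{2}|\mathbf x|^2+o(1)}\int|G_{n,\omega}(\mathbf x)|^\beta d\omega,
\end{align}
where $\omega$ stands for the other $n-mk$ particles and each $G_{n,\omega}$ is entire on $\C^{mk}$. If $G$ is entire and $\mathbf x,\mathbf x'$ lie in a fixed ball $B$, then Cauchy's estimate and the sub-mean value inequality give
\[
\big||G(\mathbf x)|^\beta-|G(\mathbf x')|^\beta\big|\leq C|\mathbf x-\mathbf x'|^{\beta\wedge1}\int_{3B}|G|^\beta.
\]
Hence the integrals in \eqref{Gomega} are locally bounded and equicontinuous. By Theorem \ref{thm:bulk} (i) and the moment bounds that follow from \eqref{chain}, the factorial moment measures converge vaguely to those of $k$ independent copies of $\cX_\beta$. The Arzel\`a--Ascoli theorem finishes the proof.
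\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:bulk}]
The function $h_1$ is constant by invariance, and $\rho_1/n\to h_1\rho$ boundedly on $\cB$. Since the mean empirical measure tends to $\mu$, we have $h_1=1$. Define $\kappa_\beta=h_2(0,0)$. Then (iii) holds, and it remains to see that $\kappa_\beta>0$. For $k=1$ and $m=2$, the function $G_{n,\omega}$ in \eqref{Gomega} has the form $G(x)G(y)$. The Cauchy--Schwarz inequality thus gives $h_2(x,y)^2\leq h_2(x,x)h_2(y,y)=\kappa_\beta^2$. If $\kappa_\beta$ were zero, $\cX_\beta$ would have at most one point, which is impossible for a process of intensity one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
As in \cite{So,BAB,SJ,Ch}, we compute factorial moments. Let $\lambda$ be the measure \eqref{intensity}. By Kallenberg's criterion (see \cite[Proposition 3.1]{Ch}), it suffices to show that $\chi^{(n)}(J)$ converges to a Poisson variable of mean $\lambda(J)$ for every $\tau>0$ and every Borel set $J\subset\{u\in\HH_+:|u|\leq\tau\}\times\C$. Since $a_n^{2+\beta}=n^{2+\beta/2}$, the bound \eqref{chain} gives, for $i<k$,
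\begin{align}\label{attach}
\int_{|w_k-w_i|\leq\tau/a_n}\rho_k(w_1,\ldots,w_k)\,d^2w_k\leq\frac Cn\,\rho_{k-1}(w_1,\ldots,w_{k-1}).
\end{align}
In particular, for a compact set $\cB'\subset\cB$, the expected number of points $(u,v)$ of $\chi^{(n)}$ in $J$ with $v\notin\cB'$ is at most $\frac Cn\int_{\C\setminus\cB'}\rho_1$. Since $\mu(\cB)=1$, the upper limit of this quantity is arbitrarily small for a suitable $\cB'$. We may thus assume that $J\subset\HH_+\times\cB'$.

The $k$-th factorial moment of $\chi^{(n)}(J)$ is the expected number of $k$-tuples of distinct pairs of particles that give points in $J$. Such a tuple is a graph without isolated vertices, say with $m$ vertices and $m'$ components. We integrate $\rho_m$ along a spanning forest. Each edge gives a factor $C/n$ by \eqref{attach}, and each root a factor at most $n$. So each type of graph contributes $\bigO(n^{2m'-m})$, which tends to zero unless the $k$ pairs are disjoint. Disjoint pairs contribute
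\[
\int_{J^k}a_n^{-2k}\rho_{2k}\Big(v_1,v_1+\frac{u_1}{a_n},\ldots,v_k,v_k+\frac{u_k}{a_n}\Big)\prod_{i=1}^kd^2u_i\,d^2v_i.
\]
The integrand is bounded by \eqref{chain}. For distinct $v_1,\ldots,v_k$, it converges to $\prod_i\kappa_\beta|u_i|^\beta\rho(v_i)^{2+\beta/2}$ by Lemma \ref{lem:corr}. Hence the $k$-th factorial moment tends to $\lambda(J)^k$ for every $k$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
With probability tending to one, all locations lie in the compact set $\cK$. In the limiting process the moduli $|u|$ are almost surely distinct, infinite in number and without accumulation point. By the continuous mapping theorem, the $k$-th point of $\chi^{(n)}$ therefore converges to the $k$-th point of the limit. In the coordinates $u=xe^{i\theta}$, the measure \eqref{intensity} is the product of $\cJ x^{\beta+1}dx$, the uniform law of $\theta$, and the law proportional to $\rho^{2+\beta/2}$. This gives the independence. It also shows that the limit of $\cJ (t_k^{(n)})^{\beta+2}/(\beta+2)$ has the Gamma law of parameter $k$, which is \eqref{density}.
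\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:comparison}}\label{app:comparison}

We may assume that $L$ is large. Put $\ell=\log L$, $R=L^{3/4}$ and $\gamma=\beta/2$. A window has $cL^2\leq n\leq L^K$, so we may condition each gas to lie in its disk $\cK$.

\subsection{A priori bounds}

With the notation \eqref{defu}, let $\cL=n+\sum_j1/q_j(z_j)$. Given the other particles, $1/q_j(z_j)$ has mean $\mathrm{area}(\cK)$. Thus $\E\cL\leq Cn$.

\begin{lemma}\label{lem:flat}
The particles are at mutual distance at least $\cL^{-C}$, and
\[
\big|u(z)-\log\big(1\wedge\min_j|z-z_j|\big)\big|\leq C\log\cL,\qquad z\in\C.
\]
\end{lemma}

\begin{proof}
By \eqref{qj}, $u_j(z_j)\geq m_j-C\log\cL$. We have $e^{u_j-m_j}=|P|e^{-nU^\mu}\leq1$, where $P$ is a polynomial and $U^\mu$ is Lipschitz. Cauchy's estimate on disks of radius $1/n$ shows that this function is $Cn$-Lipschitz. So there is a constant $C_1$ such that, with $r=\cL^{-C_1}$,
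\begin{align}\label{ujflat}
m_j-C\log\cL\leq u_j\leq m_j\qquad\text{on }D(z_j,3r).
\end{align}
In particular $D(z_j,3r)$ contains no other particle.

The function $u$ is subharmonic on $(\C\cup\{\infty\})\setminus\cS$ and vanishes at infinity. Hence $m:=\sup u$ satisfies $0\leq m=\max_\cS u\leq m_j+C$ for all $j$. By \eqref{ujflat}, $u\geq m-C\log\cL$ on the circles $\partial D(z_j,r)$. Outside these circles $u$ is superharmonic, including at infinity, so the same lower bound holds there. Evaluating at infinity gives $m\leq C\log\cL$. This proves the claim outside the disks $D(z_j,r)$. Inside them it follows from \eqref{ujflat}.
\end{proof}

From now on we use the coordinate $x$ of the window $X$, and write $\phi(x)=u(z)$. Then $\phi=U^X-V$, where $V$ is deterministic. On $D_{4L}$, it equals $\frac n2Q(z)$ up to a constant, and $\Delta V=2\pi+\bigO(L^{-10})$. For $\varphi\in C_c^2(D_{4L})$ we have
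\begin{align}\label{linstat}
\varphi(X)=\frac1{2\pi}\int\varphi\,\Delta V+\frac1{2\pi}\int\phi\,\Delta\varphi.
\end{align}
For any set $X$ of $n$ points, the average of $|\log(1\wedge\dist(\cdot,X))|^4$ over a disk of radius at least $1$ is $\bigO(\ell^4)$. To see this, treat the $1/n$-neighborhood of $X$ separately.

Let $\Theta$ be the average of $|\phi|$ over $D_{2R}$. By Lemma \ref{lem:flat}, $e^{c_0\Theta}\leq\cL$ for some $c_0>0$. Moving one particle within $\cK$ changes $\Theta$ by $\bigO(\ell)$. Integrating first over $z_j$, we get $\E[e^{c_0\Theta}/q_j(z_j)]\leq L^C\E e^{c_0\Theta}$, and so $\E[\cL e^{c_0\Theta}]\leq L^C$.

\medskip Take $X_1$ and $X_2$ independent, and use the index $i=1,2$ for the associated objects. Let $\mathcal F_i$ be generated by $X_i\setminus D_R$, and let $\delta=L^{-C_0}$ with $C_0$ large. By \eqref{qj}, each particle has a bounded density in the coordinate $x$. Together with Lemma \ref{lem:flat} and Markov's inequality, this shows that with probability $1-\bigO(1/L)$:
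\begin{itemize}
\item[(a)] the points of $X_1$ and $X_2$ are all at distance more than $4\delta$ from each other and from $\partial D_R$;
\item[(b)] $|\phi_i-\log(1\wedge\dist(\cdot,X_i))|\leq C\ell$ on $\C$, for $i=1,2$;
\item[(c)] $\E[\cL_ie^{c_0\Theta_i}\,|\,\mathcal F_i]\leq L^C$, for $i=1,2$.
\end{itemize}
We fix a realization with these properties. By independence, it suffices to prove that
\begin{align}\label{goal}
\big|\E[e^{-f(X_1)}|\mathcal F_1]-\E[e^{-f(X_2)}|\mathcal F_2]\big|\leq CL^{-c}.
\end{align}
By (b) and \eqref{linstat}, each $X_i$ has at most $CL^2$ points in $D_{3L}$, and at least $L^2$ points in $D_{2L}\setminus D_L$.

\subsection{Matching the two exterior fields}

The next lemma shows that, up to a small error, one boundary condition is turned into the other by exchanging $\bigO(L^2)$ charges.

\begin{lemma}\label{lem:glue}
There are sets $S_i$ with $X_i\cap D_L\subset S_i\subset X_i\cap D_{3L}$ and $|S_1|=|S_2|$, such that the functions $W_i=V_i-U^{X_i\setminus S_i}$ satisfy
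\begin{align}\label{gbound}
|W_2-W_1|\leq C\ell^2\qquad\text{on }D_{L-1}\cup S_1\cup S_2.
\end{align}
\end{lemma}

\begin{proof}
Let $D'=\{x\in D_{4L}:\dist(x,X_1\cup X_2)\geq\delta\}$. Let $\psi(x)=\psi_0(x/L)$, where $\psi_0:\C\to[0,1]$ is smooth, equal to $1$ on $D_2$ and supported in $D_3$. Put $\sigma=\psi\cdot(X_2-X_1)$ and $h=\phi_2-\phi_1$. Then
\[
\Delta(\psi h)=2\pi\sigma-\psi\,\Delta(V_2-V_1)+2\nabla\cdot(h\nabla\psi)-h\,\Delta\psi.
\]
By (b), the average of $|h|^4$ over $D_{3L}$ is $\bigO(\ell^4)$, and $h=\bigO(\ell)$ on $D'$. We integrate the identity against $1$ and against $\log|x-\cdot|$, and use H\"older's inequality. This yields
\begin{align}\label{sigma}
\sigma(\C)=\bigO(\ell),\qquad U^\sigma=\bigO(\ell^2)\quad\text{on }D'.
\end{align}

We now round the weights $\psi(y)\in[0,1]$, $y\in X_1\cup X_2$, in the manner of Beck and Fiala \cite{BF}. Subdivide $[-4L,4L)^2$ dyadically until each square contains at most one point. By (a) there are $\bigO(\ell)$ generations. We treat the squares from the smallest to the largest, in such a way that a treated square contains at most $3$ weights in $(0,1)$. A square whose children have been treated contains at most $12$ such weights. As long as there are more than $3$, we can vary them along a line without changing the total mass or the two first moments of the signed measure, until one of them reaches $0$ or $1$.

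The change made in one square is a measure of total variation at most $12$, with zero mass and zero first moments. Its potential at $x\in D'$ is always $\bigO(\ell)$. By Taylor's formula it is $\bigO(k^{-2})$ if the square is at least $k\geq1$ side lengths away from $x$. Each generation thus contributes $\bigO(\ell+\sum_{k\leq8L/\delta}k^{-1})=\bigO(\ell)$, and \eqref{sigma} still holds at the end.

Set the last $3$ fractional weights to $0$. Then make the total mass vanish by setting to $0$ the weights of $\bigO(\ell)$ points in $D_{2L}\setminus D_L$. Let $S_i$ be the set of points of $X_i$ of weight $1$. We have $U^{S_2}-U^{S_1}=\bigO(\ell^2)$ on $D'$. Since $W_i=U^{S_i}-\phi_i$, the bound \eqref{gbound} holds on $D'$. On the disks $D(y,\delta)$, $y\in S_1\cup S_2$, we have $\Delta(W_2-W_1)=\bigO(L^{-10})$, so the bound extends to them by the maximum principle.
\end{proof}

Let $d=|S_1|\leq CL^2$, $\eta_i=S_i\setminus D_R$, $Y=\eta_1\cup\eta_2$ and $g=W_2-W_1$. Define $\Psi_i$ by \eqref{Phi} with $W=W_i$. The conditional law of $X_i\cap D_R$ given $\mathcal F_i$ is proportional to $\Psi_i(A\cup\eta_i)^2dA$. We use the notation of Section \ref{sec:estimates} with $W=W_1$ and $\eta=\eta_1$, and set $T=e^{\ell^3}$.

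\subsection{The two ends of the interpolation}

\begin{lemma}\label{lem:ends}
The laws $P_{1/T,0}$ and $P_{T,0}$ are within $\bigO(L^{-1/5})$, in total variation, of the conditional laws of $X_1\cap D_R$ given $\mathcal F_1$ and of $X_2\cap D_R$ given $\mathcal F_2$, respectively.
\end{lemma}

\begin{proof}
Let $P^i$ be the law proportional to $\Psi_1(A\cup\eta_i)^2dA$. Then $P^1$ is the first conditional law, and $P^2$ is the second one tilted by $e^{\beta g(A)}$. In this proof, $\cL_i$ and $\Theta_i$ are evaluated at the configuration $A\cup(X_i\setminus D_R)$.

\underline{Step 1: the tilt is small.} By \eqref{gbound} and $\Delta g=\bigO(L^{-10})$ on $D_L$, we have $|\nabla g|\leq C\ell^2/L$ on $D_{2R}$. Multiplying $g-g(0)$ by a cutoff, we get $\varphi\in C_c^2(D_{2R})$ with $\varphi=g-g(0)$ on $D_R$ and $|\Delta\varphi|\leq C\ell^2/(LR)$. Since $|A|$ is fixed, \eqref{linstat} gives a number $g_0$, independent of $A$, such that
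\[
\beta|g(A)-g_0|\leq\varepsilon\Theta_2,\qquad\varepsilon=C\ell^2R/L.
\]
By (c) and Jensen's inequality, $\E[e^{\varepsilon\Theta_2}|\mathcal F_2]\leq L^{C\varepsilon/c_0}=1+\bigO(\varepsilon\ell)$. So $P^2$ is within $\bigO(\varepsilon\ell)$ of the second conditional law. Using (c) again, we also get
\begin{align}\label{Lbound}
\int\cL_i\,dP^i\leq L^C,\qquad i=1,2.
\end{align}

\underline{Step 2: single moves.} Write $\langle\xi,\xi'\rangle=\int\Psi_1(A\cup\xi)\Psi_1(A\cup\xi')dA$. Suppose that $\xi\subset Y$ is obtained from $\eta_i$ by removing one site, adding one site, or replacing one site by another. We claim that
\begin{align}\label{move}
\langle\xi,\xi\rangle\leq e^{C\ell^2}\langle\eta_i,\eta_i\rangle.
\end{align}
Let $S=A\cup\eta_i$, and let $S'$ be obtained from $S$ by moving one point to a new position in $D_R\cup Y$. The ratio $\Psi_i(S')^2/\Psi_i(S)^2$ is the ratio of the values of the corresponding $q_j$ at the new and old positions. By \eqref{qj} it is at most $L^C\cL_i$. By \eqref{gbound}, it follows that $\Psi_1(S')^2\leq e^{C\ell^2}\cL_i\Psi_1(S)^2$.

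In the three cases we move, respectively, the removed site to a point of $D_R$, a point of $A$ to the added site, or the old site to the new one. We integrate over $A$ and, in the first case, over the new point. The factorials and areas that appear contribute at most $L^C$, so \eqref{Lbound} gives \eqref{move}.

\underline{Step 3: the zeros of $Z$.} For $f=0$ we have $Z(t)=\sum_{\xi,\xi'}t^{|\xi\triangle\eta_1|+|\xi'\triangle\eta_1|}\langle\xi,\xi'\rangle$, and only the terms with $|\xi|=|\xi'|$ are nonzero. So $Z$ is even, and by Proposition \ref{prop:LY} its zeros are purely imaginary:
\[
Z(t)=Z(0)\prod_j(1+\lambda_jt^2),\qquad\lambda_j>0,\qquad Z(0)=\langle\eta_1,\eta_1\rangle.
\]
The coefficient of $t^2$ is a sum of $\bigO(|Y|^2)$ terms $\langle\xi,\xi'\rangle$, in which $\xi$ and $\xi'$ are equal to $\eta_1$ or are as in Step 2. By \eqref{move} and the Cauchy--Schwarz inequality, $\sum_j\lambda_j\leq e^{C\ell^2}$. Hence $Z(1/T)\leq(1+1/L)Z(0)$. Since $\Phi_t(A)\geq\Psi_1(A\cup\eta_1)$, we obtain $P_{1/T,0}\geq(1+1/L)^{-1}P^1$, so these two laws are within $1/L$ of each other.

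Finally, $|\xi\triangle\eta_2|=|Y|-|\xi\triangle\eta_1|$. The same argument for $t^{2|Y|}Z(1/t)$ thus compares $P_{T,0}$ with $P^2$.
\end{proof}

\subsection{The gas is not depleted along the interpolation}

\begin{lemma}\label{lem:deplete}
Let $t\in[1/T,T]$, $0\leq f\leq\ell$, $|x|\leq\sqrt L$ and $L^{2/3}\leq s\leq R/16$. With $P_{t,f}$-probability at least $1-e^{-L^2}$, the annulus $\{a:s<|a-x|<2s\}$ contains at least $s^2$ points.
\end{lemma}

\begin{proof}
Let $\omega_y$ be the uniform probability measure on $\partial D(y,\delta)$, and let $\bar S=\sum_{y\in S}\omega_y$. For $S\subset D_R\cup Y$ with $|S|=d$, subharmonicity of the logarithm gives
\[
\log\Pi(S)\leq\frac12\int U^{\bar S}d\bar S-\frac d2\log\delta,
\]
with equality for $S=S_1$ by (a). Put $\sigma=\bar S-\bar S_1$ and $H(y)=\int U^{\bar S_1}d\omega_y-W_1(y)$. Since $\sigma$ has zero mass, expanding the energy yields
\[
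\frac1\gamma\log\frac{\Psi_1(S)}{\Psi_1(S_1)}\leq-\frac1{4\pi}\int|\nabla U^\sigma|^2+H(S)-H(S_1).
\]
If $\dist(y,S_1)\geq2\delta$, then $H(y)=\phi_1(y)\leq C\ell$. Otherwise $H(y)=\phi_1(y)-\log\dist(y,X_1)+\bigO(\ell)=\bigO(\ell)$, by (a) and (b). Hence $H(S)-H(S_1)\leq CL^2\ell$.

Choose a smooth $\varphi$ with values in $[0,1]$, supported in the annulus at distance at least $1$ from its boundary, with $\int\varphi\geq3s^2$, $|\nabla\varphi|\leq C/s$ and $|\Delta\varphi|\leq C/s^2$. By \eqref{linstat} and (b), $\int\varphi\,d\bar S_1\geq2s^2$. If $S$ has fewer than $s^2$ points in the annulus, then $|\int\varphi\,d\sigma|\geq s^2$. Since $\int|\nabla\varphi|^2\leq C$, this forces $\int|\nabla U^\sigma|^2\geq cs^4\geq cL^{8/3}$.

We have $\Phi_t(A)\leq(2T)^{|Y|}\max_\xi\Psi_1(A\cup\xi)$, and $dA$ has total mass $e^{\pi R^2}$. So the depleted configurations contribute to $Z$ at most
\[
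\Psi_1(S_1)^2\exp\big(CL^2\ell^3-cL^{8/3}\big).
\]
For a lower bound on $Z$, keep only the term $\xi=\eta_1$, and only the sets $A$ that consist of one point in each disk $D(a,\delta)$, $a\in S_1\cap D_R$. Jensen's inequality, subharmonicity and $\Delta W_1\leq7$ give
\[
Z\geq\Psi_1(S_1)^2(\pi\delta^2)^de^{-d\ell-Cd}\geq\Psi_1(S_1)^2e^{-CL^2\ell}.
\]
The lemma follows by dividing the two bounds.
\end{proof}

\subsection{Conclusion}

Let $f$ be as in Theorem \ref{thm:comparison}, and let $\alpha\in[0,1]$, $t\in[1/T,T]$ and $x\in D_{\sqrt L}$. We apply Proposition \ref{prop:MW} to $\alpha f$, with $r=L^{2/3}$. The range $2r\leq|a-x|\leq R/8$ contains at least $c\ell$ disjoint annuli as in Lemma \ref{lem:deplete}, and each of them that is not depleted adds at least $1/4$ to $\Sigma$. We may therefore take $b=c\ell/4$, and obtain $M/\sqrt{ZN}\leq CL^{-c}$, uniformly in $\alpha$, $t$ and $x$.

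By Proposition \ref{prop:LY}, $\log(N/Z)$ then varies by at most $C\ell^3L^{-c}$ over $t\in[1/T,T]$. Differentiating $\log Z$ with respect to $\alpha$ gives
\[
-\log\int e^{-f(A)}dP_{t,0}(A)=\int_0^1\!\int f(x)\,e^{-\alpha f(x)}\,\frac NZ\,d^2x\,d\alpha,
\]
where $N$ and $Z$ are computed with $\alpha f$. The integrand is nonnegative, so the values of the left-hand side at $t=1/T$ and $t=T$ agree up to a factor $1+\bigO(\ell^3L^{-c})$. Since $ye^{-y}$ is bounded for $y\geq0$, the two Laplace functionals differ by $\bigO(\ell^3L^{-c})$. With Lemma \ref{lem:ends}, this proves \eqref{goal}, and hence Theorem \ref{thm:comparison}. \qed

\section{Proofs of Propositions \ref{prop:LY} and \ref{prop:MW}}\label{app:ineq}

We call a polynomial \emph{stable} if it is identically zero, or does not vanish when all variables have positive real part. We use the following standard facts \cite{COSW}. Stability is preserved by:
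\begin{itemize}
\item products, and coefficientwise limits of bounded degree;
\item identifying variables, and multiplying a variable by a nonnegative number;
\item the inversion $P\mapsto zP(1/z)$ in a variable $z$ of degree at most one;
\item the operators $\sum_jc_j\partial_{z_j}$ with $c_j\geq0$.
\end{itemize}
Moreover, if a random set $S$ of fixed size has a stable generating polynomial, then the events $\{x\in S\}$ and $\{y\in S\}$ are nonpositively correlated for $x\neq y$ \cite[Theorem 5.6]{Br}. The next lemma is proved in Appendix \ref{app:stable}.

\begin{lemma}\label{lem:stable}
Let $0<\gamma\leq2$, let $E\subset\C$ be finite, and let $d\geq0$. Then the polynomial
\[
\sum_{S\subset E,\ |S|=d}\Pi(S)^\gamma\prod_{x\in S}z_x
\]
is stable.
\end{lemma}

The next proof glues two layers by a contraction in the tradition of Asano \cite{As} and Heilmann and Lieb \cite{HL}. Influence bounds were derived from zero-free regions in \cite{CLV}, and the function $G$ below is the one used by Agler and Young \cite{AY} for the symmetrized bidisc.

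\begin{proof}[Proof of Proposition \ref{prop:LY}]
We claim that the polynomial
\begin{align}\label{F}
F(t,z,w)=Z+(z+w)M+zwN
\end{align}
is stable. Let $\nu=e^{-\beta W-f}\mathbf 1_{D_R}d^2a$. The coefficients of $F$ are integrals, against powers of $\nu$, of continuous functions that vanish when two points of $A$ coincide. By weak approximation, it suffices to prove the claim when $\nu$ is replaced by a measure $\sum_{a\in E}\nu_a\delta_a$, with $E\subset D_R\setminus\{x\}$ finite.

Apply Lemma \ref{lem:stable} to $E\cup\{x\}\cup Y$. Multiply the variables of $\{x\}\cup Y$ by $e^{-\gamma W}$, invert those of $\eta$, and set all variables of $Y$ equal to $t$. This shows that
\[
P(t,\mathbf z)=\sum_{A\subset E\cup\{x\}}\ \sum_{\substack{\xi\subset Y\\|\xi|=d-|A|}}t^{|\xi\triangle\eta|}\,\Pi(A\cup\xi)^\gamma e^{-\gamma W((A\cup\xi)\setminus E)}\prod_{a\in A}z_a
\]
is stable, and so is $P(t,\mathbf z)P(t,\mathbf w)$. For each $a\in E$, apply to this product the map
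\[
c_{00}+c_{10}z_a+c_{01}w_a+c_{11}z_aw_a\longmapsto c_{00}+\nu_ac_{11}.
\]
This map preserves stability: it consists of inverting $w_a$, applying $\partial_{w_a}+\nu_a\partial_{z_a}$, and setting $z_a=w_a=0$. The result is $F(t,z_x,w_x)$, which proves the claim.

Since $Z>0$ at $t=1$, none of the stable polynomials $F$, $Z+zM$ and $Z$ is identically zero. In particular $Z\neq0$ for $\re t>0$. Put $m=M/Z$ and $\varrho=N/Z$. For fixed $z$ with $\re z>0$, the function
\[
G(t)=\frac{m+z\varrho}{1+zm}
\]
is holomorphic for $\re t>0$. By \eqref{F}, $1+wG\neq0$ whenever $\re w>0$, so $\re G\geq0$. The Schwarz--Pick lemma gives $t|G'(t)|\leq\re G(t)$ for $t>0$. Let $z\to iy$ with $y>0$, and multiply by $|1+iym|^2$. We get
\[
t\,\big|m'(1+y^2\varrho)-y^2m\varrho'+iy\varrho'\big|\leq m(1+y^2\varrho).
\]
Keeping only the imaginary part and choosing $y=\varrho^{-1/2}$, we find $t|\varrho'|\leq2m\sqrt\varrho$. This is \eqref{LY}.
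\end{proof}

The next proof is a variant of the deformation argument for the Mermin--Wagner theorem, see \cite{Pf}. Instead of two opposite deformations we use a complex circle of deformations, over which the Coulomb interaction averages out exactly.

\begin{proof}[Proof of Proposition \ref{prop:MW}]
Let $\psi:(0,\infty)\to[0,1]$ be smooth, supported in $(r,R/4)$ and equal to $1$ on $[2r,R/8]$, with $\psi'(s)^2\leq C\psi(s)/s^2$. The square of a standard cutoff has these properties. Writing $s=|a-x|$, set
\[
v(a)=\psi(s)\frac{a-x}{s^2},\qquad \mathcal T_\vartheta(a)=a+\epsilon e^{i\vartheta}v(a),\qquad\epsilon=\tfrac1{28}.
\]
We have $|v|^2\leq\psi(s)/s^2$ and $|\nabla v|^2\leq C\psi(s)/s^4$. For large $r_0$, the map $\mathcal T_\vartheta$ is thus a diffeomorphism of $D_R$ that is the identity on $D(x,r)$. So it preserves $f(A)$. Let $J_\vartheta(A)$ be the product of its Jacobians at the points of $A$.

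Let $F_0(A)$ and $F_1(A)$ be the integrands of $Z$ and $N$, so that $M=\int\sqrt{F_0F_1}\,dA$. Introduce the probability measures $d\pi_0=(1-\cos\vartheta)\frac{d\vartheta}{2\pi}$ and $d\pi_1=(1+\cos\vartheta)\frac{d\vartheta}{2\pi}$. We change variables by $\mathcal T_\vartheta$ in $Z$ and $N$, and average with $\pi_0$ and $\pi_1$ respectively. The inequalities of Cauchy--Schwarz and Jensen then give
\begin{align}\label{MW1}
\sqrt{ZN}\geq\int_{F_0F_1>0}\sqrt{F_0F_1}\,e^{\Gamma}dA,\qquad
\Gamma(A)=\frac12\sum_{i=0}^1\int\log\frac{F_i(\mathcal T_\vartheta A)J_\vartheta(A)}{F_i(A)}\,d\pi_i(\vartheta).
\end{align}

Fix $A$ with $F_0F_1>0$. The terms of the sums $\Phi_t(A)$ and $\Phi_t(A\cup\{x\})$ define two probability laws for $\xi$. Let $p_0(y)$ and $p_1(y)$ be the probabilities of $\{y\in\xi\}$ under these laws. Both laws come from one random subset of $Y\cup\{x\}$ of size $d-|A|$, conditioned not to contain $x$ and to contain $x$, respectively. The weights of this random set are $\Pi^\gamma$ times one-site factors, so Lemma \ref{lem:stable} applies to it. Hence
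\begin{align}\label{negcorr}
p_0(y)\geq p_1(y),\qquad\sum_{y\in Y}\big(p_0(y)-p_1(y)\big)=1.
\end{align}
Put $p_0(x)=0$ and $p_1(x)=1$. Jensen's inequality for the sum over $\xi$ gives
\[
\log\frac{F_i(\mathcal T_\vartheta A)J_\vartheta(A)}{F_i(A)}\geq\Lambda(\vartheta)+\beta\sum_{a\in A}\sum_{y\in Y\cup\{x\}}p_i(y)\log\Big|1+\frac{\epsilon e^{i\vartheta}v(a)}{a-y}\Big|,
\]
where
\[
\Lambda(\vartheta)=\beta\sum_{\{a,a'\}\subset A}\log\Big|1+\epsilon e^{i\vartheta}\frac{v(a)-v(a')}{a-a'}\Big|-\beta\big(W(\mathcal T_\vartheta A)-W(A)\big)+\log J_\vartheta(A).
\]

Since $\frac12(\pi_0+\pi_1)$ is uniform, $\Lambda$ enters $\Gamma$ through its mean over the circle. Its first sum has mean zero by harmonicity. Its second term has mean at least $-\frac74\beta\epsilon^2\sum_a|v(a)|^2$, because $\Delta W\leq7$. The Jacobian at a point is $|1+\epsilon e^{i\vartheta}\partial v|^2-\epsilon^2|\bar\partial v|^2$, so the third term has mean at least $-C\sum_a|\nabla v(a)|^2$.

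For $|w|<1$, the integral of $\log|1+e^{i\vartheta}w|$ is $-\frac12\re w$ against $\pi_0$, and $\frac12\re w$ against $\pi_1$. The remaining terms therefore contribute to $\Gamma$
\[
\frac{\beta\epsilon}4\sum_{a\in A}\re\Big(\frac{v(a)}{a-x}-\sum_{y\in Y}\big(p_0(y)-p_1(y)\big)\frac{v(a)}{a-y}\Big)\geq\frac{\beta\epsilon}8\sum_{a\in A}\frac{\psi(s)}{s^2}.
\]
Here we used \eqref{negcorr}, and the fact that $|a-y|\geq R/2\geq2s$ when $v(a)\neq0$. Altogether, for large $r_0$,
\[
\Gamma\geq\Big(\frac{\beta\epsilon}8-\frac{7\beta\epsilon^2}4-\frac C{r^2}\Big)\sum_{a\in A}\frac{\psi(s)}{s^2}\geq\frac\beta{500}\,\Sigma.
\]
By \eqref{MW1}, the set $\{\Sigma\geq b\}$ contributes at most $e^{-\beta b/500}\sqrt{ZN}$ to $M$. By the Cauchy--Schwarz inequality, its complement contributes at most $P_{t,f}(\Sigma<b)^{1/2}\sqrt{ZN}$.
\end{proof}

\section{Proof of Lemma \ref{lem:stable}}\label{app:stable}

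This lemma is auxiliary and we claim no priority for it; we include a full proof to keep the paper self-contained. The weaker property of log-concavity was proved for fractional powers of determinants in \cite{ALOV}. The lemma fails for $\gamma>2$: if $d=2$ and $E$ is the set of vertices of a square, the quadratic form has two positive eigenvalues.

We may assume $1\leq d\leq|E|$. For $\gamma=2$, the Cauchy--Binet formula writes the polynomial as $\det(\sum_xz_x\mathbf v_x\mathbf v_x^*)$, with $\mathbf v_x=(1,x,\ldots,x^{d-1})^{\mathsf T}$. When all $\re z_x>0$ this matrix has a positive definite Hermitian part, so it is invertible.

Now let $\gamma=2(1-\theta)$ with $0<\theta<1$. We lower the exponent from $2$ to $\gamma$ by immersing the particles in a dielectric made of small conducting circles.

\medskip\underline{Step 1: conducting circles.} Let $C_1,\ldots,C_q$ be circles that bound disjoint closed disks not meeting $E$. For $S\subset E$, define
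\[
\mathcal D(S)=\inf\Big\{\int_\C|\nabla h|^2:\ h\in H^1_{\rm loc}(\C),\ h-U^S\text{ is constant on each }C_a\Big\}.
\]
We show that the polynomial with coefficients $\Pi(S)^2e^{\mathcal D(S)/2\pi}$, $|S|=d$, is stable.

Add to $E$ a fine discretization of the circles, and take the polynomial for $\gamma=2$ of degree $d+qm$. For each circle, differentiate $m$ times in a positive direction supported on that circle. Then set the new variables to zero and refine the discretization. It follows that the coefficients
\[
\int\Pi(S\cup T_1\cup\dots\cup T_q)^2\prod_a\prod_{y\in T_a}c(y)|dy|
\]
define a stable polynomial, where $T_a$ consists of $m$ points of $C_a$, and $c$ is any positive continuous function. Let $\sigma_a$ be $T_a$ minus the uniform measure of mass $m$ on $C_a$. In the interaction between different circles, or between a circle and $S$, the uniform measures produce only one-particle factors. We cancel them by the choice of $c$ and by rescaling the $z_x$. So the coefficients
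\begin{align}\label{CUE}
\Pi(S)^2\,\E\exp\Big(2\sum_a\int U^Sd\sigma_a+\sum_{a\neq b}\int U^{\sigma_a}d\sigma_b\Big)
\end{align}
define a stable polynomial, where the $T_a$ are independent circular unitary ensembles of size $m$.

Let $\mathbf y$ be the sequence of real and imaginary parts of the numbers $\sqrt{2/k}\int e^{ik\vartheta}d\sigma_a$, for $k\geq1$ and $a\leq q$, where $\vartheta$ is the angle on $C_a$. The strong Szeg\H o theorem, in its monotone form \cite[Chapter 6]{Si}, says that for every finitely supported real sequence $\mathbf l$,
\begin{align}\label{szego}
\E e^{\langle\mathbf l,\mathbf y\rangle}\uparrow e^{|\mathbf l|^2/2},\qquad\text{as }m\to\infty.
\end{align}
The exponent in \eqref{CUE} has the form $\langle\mathbf b_S,\mathbf y\rangle-\frac12\langle\mathbf y,\mathsf A\mathbf y\rangle$, with $\mathsf A$ symmetric. The entries of $\mathbf b_S$ and $\mathsf A$ decay geometrically, because the disks are disjoint from each other and from $E$. In particular $\mathsf A$ is trace class. By \eqref{szego}, the exponent converges in law to the same expression in independent standard Gaussian variables.

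A vector $\mathbf y\in\ell^2$ represents a distribution $\sigma$ of finite energy on the circles, neutral on each of them. Expanding the logarithm in a Fourier series gives
\[
\tfrac12\langle\mathbf y,(1+\mathsf A)\mathbf y\rangle=-\int U^\sigma d\sigma=\frac1{2\pi}\int|\nabla U^\sigma|^2.
\]
So $1+\mathsf A$ is positive definite. By compactness, the negative part $\mathsf A_-$ has norm less than $1$. Choose $p>1$ with $p\|\mathsf A_-\|<1$. Writing the exponential of a nonnegative quadratic form as a Gaussian average of linear exponentials, \eqref{szego} gives
\[
\E e^{-\frac p2\langle\mathbf y,\mathsf A\mathbf y\rangle}\leq\det(1-p\mathsf A_-)^{-1/2},
\]
first for finite truncations of $\mathbf y$ and then in general by Fatou's lemma. Likewise, all moments of $e^{\langle\mathbf b_S,\mathbf y\rangle}$ are bounded in $m$. We may thus pass to the limit in \eqref{CUE}. The expectation tends to $\det(1+\mathsf A)^{-1/2}$ times the exponential of
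\[
\tfrac12\langle\mathbf b_S,(1+\mathsf A)^{-1}\mathbf b_S\rangle=\sup_\sigma\Big(2\int U^Sd\sigma-\frac1{2\pi}\int|\nabla U^\sigma|^2\Big)=\frac{\mathcal D(S)}{2\pi}.
\]
The last equality holds because, for the Dirichlet inner product, the orthogonal complement of the potentials $U^\sigma$ consists of the functions that are constant on each circle. This completes Step 1.

\medskip\underline{Step 2: choice of the circles.} We use the coated disks of Hashin and Shtrikman \cite{HS}. For small $\delta>0$, let
\[
\Omega=\{z:\delta<|z-x|<1/\delta\text{ for all }x\in E\},\qquad
\psi_S(z)=\sum_{x\in S}\log\big(\min\{\max\{|z-x|,\delta\},1/\delta\}\big).
\]
Then $\psi_S=U^S$ on $\Omega$. For $x\neq y$, Green's formula gives $\frac1{2\pi}\int\nabla\psi_{\{x\}}\cdot\nabla\psi_{\{y\}}=-\log(\delta|x-y|)+\bigO(\delta)$. Hence, with $c_\delta$ independent of $S$,
\begin{align}\label{psiS}
\frac1{2\pi}\int_\C|\nabla\psi_S|^2=c_\delta-2\log\Pi(S)+\bigO(\delta),\qquad\int_{\C\setminus\Omega}|\nabla\psi_S|^2=\bigO(\delta).
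\end{align}
For the second estimate, note that $\nabla\psi_S$ is bounded on the small disks, and that outside $\Omega$ and these disks it is $\bigO(\delta)$ and supported in a set of area $\bigO(1/\delta)$.

Take finitely many disjoint closed disks $B_a\subset\Omega$ with centers $b_a$. Let $C_a$ be concentric with $B_a$, with $s$ times its radius, where $s^2=\theta/(2-\theta)$. In $B_a$, expand $\psi_S-\psi_S(b_a)$ in homogeneous harmonic polynomials, and let $e_k$ be the Dirichlet energy in $B_a$ of the term of degree $k$. By separation of variables, the least energy in $B_a$ of a function equal to $\psi_S-\psi_S(b_a)$ on $C_a$ is
\[
\sum_{k\geq1}\frac{2s^{2k}}{1+s^{2k}}e_k\geq\theta e_1.
\]
If the function must also vanish on $\partial B_a$, the least energy is
\[
\sum_{k\geq1}\frac{2s^{2k}}{1-s^{2k}}e_k\leq\frac\theta{1-\theta}\int_{B_a}|\nabla\psi_S|^2.
\]
Let $w_a$ be the minimizer of the second problem, extended by zero. It is orthogonal to $\psi_S$, which is harmonic in $B_a$. We use the first formula in each $B_a$ for a lower bound, and the test function $h=\theta\psi_S+(1-\theta)\sum_aw_a$ for an upper bound. This gives
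\[
\theta\sum_a\mathrm{area}(B_a)\,|\nabla\psi_S(b_a)|^2\leq\mathcal D(S)\leq\theta\int_\C|\nabla\psi_S|^2.
\]
By Vitali's covering theorem, the disks can be chosen so small, and filling so much of $\Omega$, that the left-hand side is within $\delta$ of $\theta\int_\Omega|\nabla\psi_S|^2$ for every $S$. By \eqref{psiS},
\[
e^{-\theta c_\delta}\,\Pi(S)^2e^{\mathcal D(S)/2\pi}\longrightarrow\Pi(S)^{2-2\theta}=\Pi(S)^\gamma,\qquad\text{as }\delta\to0.
\]
Stability passes to the limit, and the lemma is proved. \qed

\end{document}
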